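\documentclass[10pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,titlesec,enumitem}
\usepackage[parfill]{parskip}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\iu}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\sep}{\mathsf s}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Div}{div}
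\titleformat{\section}[block]{\normalfont\filcenter}{\Large\thesection.}{.7em}{\Large\scshape}
\titleformat{\subsection}[runin]{\normalfont}{\large\bfseries\thesubsection.}{.5em}{\large\bfseries}[.]

\title{\scshape Fluctuations in Quantum Unique Ergodicity\\ Throughout the Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the overlap $\langle u,Au\rangle$ of an eigenvector of an $N\times N$ Wigner matrix with a deterministic traceless matrix $A$. For every eigenvector, in the bulk, at the edge or in between, the normalized overlap is asymptotically Gaussian if and only if $\|A\|/\|A\|_{\HS}\to0$. Its Kolmogorov distance to the Gaussian is $O(\|A\|/\|A\|_{\HS}+N^{-1/2+\eps})$. The exponent $1/2$ is optimal, and the entries may be discrete. More generally, polynomial observables of finitely many eigenvectors are distributed like those of independent Gaussian vectors, up to an error $N^{-1/2+\eps}$ for smooth test functions. The proof integrates by parts along rotations of the eigenbasis. Its only random matrix inputs are rigidity and delocalization.
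\end{abstract}

\section{Introduction}

Quantum unique ergodicity (QUE) predicts that all high-energy eigenstates of a quantized chaotic system equidistribute \cite{RS}. Wigner matrices are a model in which this prediction is a theorem, and in which one can go on to ask for the law of the error.

Let $H$ be an $N\times N$ Wigner matrix with eigenvalues $\lambda_1\le\dots\le\lambda_N$ and orthonormal eigenvectors $u_1,\dots,u_N$. Let $A$ be deterministic, self-adjoint and traceless, and write $\|A\|_{\HS}^2=\Tr A^2$. The sharp form of QUE says that $|\langle u_k,Au_k\rangle|\le N^{-1+\eps}\|A\|_{\HS}$ with very high probability \cite{CEH}. The natural variable is therefore
\begin{equation}\label{e:p}
\widehat p_k=\sqrt{\frac\beta2}\,\frac{N\langle u_k,Au_k\rangle}{\|A\|_{\HS}},
\end{equation}
where $\beta=1$ for real and $\beta=2$ for complex matrices. In the Gaussian ensembles $u_k$ is uniform on the sphere, and $\widehat p_k$ is asymptotically standard normal exactly when $\|A\|/\|A\|_{\HS}\to0$.

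For general Wigner matrices, this limit has been proved in three regimes. Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES2,CES3} treated bulk indices with $\|A\|_{\HS}\ge N^\delta\|A\|$. Benigni and Lopatto \cite{BL1} treated all indices when $A$ is a centered projection whose rank is large but polynomially smaller than $N$. Benigni, Chen, Lopatto and Xie \cite{BCLX} treated indices within $N^{1-\tau}$ of an edge, for $\|A\|\le1$ and $\Tr A^2\ge N^{1-\delta(\tau)}$. The last paper left open the indices between edge and bulk, and asked whether $\Tr A^2\gg1$ suffices.

We answer both questions. We prove the central limit theorem for every index under the necessary and sufficient condition on $A$, with a Berry--Esseen bound of optimal order up to a factor $N^\eps$.

\subsection{Main Results}
Let $\F=\R$ if $\beta=1$ and $\F=\C$ if $\beta=2$.

\begin{definition}[Wigner matrix]\label{d:wigner}
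A Wigner matrix is a self-adjoint $H\in\F^{N\times N}$ whose entries $(h_{ab})_{a\le b}$ are independent and centered, with $\E|h_{ab}|^2=N^{-1}$ for $a<b$ and $\E h_{aa}^2=\mathsf dN^{-1}$ for a fixed $\mathsf d>0$. If $\beta=2$, we also require $\E h_{ab}^2=0$ for $a<b$. Finally, $\E|\sqrt Nh_{ab}|^r\le\mu_r$ for every $r$, with constants $\mu_r$ independent of $N,a,b$.
\end{definition}

The entries need not be identically distributed. If an eigenvalue is multiple, any measurable choice of eigenvectors is allowed. Constants may depend on $\mathsf d$ and the $\mu_r$.

\begin{theorem}[Central limit theorem]\label{t:clt}
Let $H$ be a Wigner matrix and $\mathcal N$ a standard real Gaussian. For every $\eps>0$ there is $C>0$ such that, for all $k\in\llbracket1,N\rrbracket$ and all nonzero traceless self-adjoint $A\in\F^{N\times N}$,
\begin{equation}\label{e:BE}
\sup_{x\in\R}\big|\P(\widehat p_k\le x)-\P(\mathcal N\le x)\big|\le C\left(\frac{\|A\|}{\|A\|_{\HS}}+N^{-1/2+\eps}\right).
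\end{equation}
Along any sequences $k_N$ and $A_N$, we have $\widehat p_k\to\mathcal N$ in distribution if and only if $\|A\|/\|A\|_{\HS}\to0$.
\end{theorem}

For example, the mass of $u_k$ on a set $\mathcal I$ of coordinates has Gaussian fluctuations if and only if $\min(|\mathcal I|,N-|\mathcal I|)\to\infty$.

We deduce Theorem~\ref{t:clt} from a comparison that also covers non-Gaussian limits, joint laws, and observables of higher degree.

\begin{definition}[Observables]\label{d:obs}
A tensor of degree $n$ is an element $T\in(\C^N)^{\otimes n}$, each of whose $n$ slots is declared linear or antilinear. We set
\[
T(v_1,\dots,v_n)=\langle T,v_1^\sharp\otimes\dots\otimes v_n^\sharp\rangle,
\]
where $\sharp$ is the identity in a linear slot and entrywise conjugation in an antilinear slot. Contracting two slots means summing the entries of $T$ over equal values of the two indices. Let $\|T\|_*$ be the largest Euclidean norm among $T$ and all tensors obtained from it by contracting disjoint pairs of slots. A normalized observable of $y_1,\dots,y_m\in\F^N$ is a function $t(y)=T(y_{j_1},\dots,y_{j_n})$ with $\|T\|_*\le1$. The indices $j_1,\dots,j_n$ may repeat.
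\end{definition}

For $T(v)=\langle w,v\rangle$ we have $\|T\|_*=\|w\|$. For $T(v,w)=\langle v,Aw\rangle$ we have $\|T\|_*=\max(\|A\|_{\HS},|\Tr A|)$.

Let $\sigma_1,\sigma_2,\dots$ be uniform on the unit sphere of $\F$, and let $g_1,g_2,\dots$ be standard Gaussian vectors in $\F^N$, with $\E|g_i(a)|^2=1$. All are independent of each other and of $H$.

\begin{theorem}[Universality]\label{t:univ}
Fix $m,n,p,q\in\mathbb N$ and $\eps>0$. There is $C>0$ such that the following holds. Let $t=(t_1,\dots,t_p)$ be normalized observables of degree at most $n$. Let $f\colon\C^p\to\R$ be $C^4$, with all partial derivatives of order $0,\dots,4$ bounded by $(1+|x|)^q$. Then for all distinct $k_1,\dots,k_m\in\llbracket1,N\rrbracket$,
\[
\Big|\E f\big(t(\sqrt N\sigma_1u_{k_1},\dots,\sqrt N\sigma_mu_{k_m})\big)-\E f\big(t(g_1,\dots,g_m)\big)\Big|\le CN^{-1/2+\eps}.
\]
\end{theorem}

In particular, the diagonal overlaps of distinct eigenvectors are asymptotically independent. A quartic example is the inverse participation ratio: for $\beta=1$ and any indices $k=k_N$,
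\begin{equation}\label{e:ipr}
\sqrt{\frac N{24}}\Big(N\sum_au_k(a)^4-3\Big)\to\mathcal N\quad\text{in distribution}.
\end{equation}

The proof requires two a priori estimates, which we also establish. For a tensor of degree $n$, let
\[
\Lambda_T(H)=N^{n/2}\sup\big\{|T(v_1,\dots,v_n)|:\ v_1,\dots,v_n\in\F^N\text{ unit eigenvectors of }H\big\}.
\]
Let $\Delta_k=N^{-2/3}\min(k,N+1-k)^{-1/3}$ be the typical eigenvalue spacing.

\begin{theorem}[Thermalization in every degree]\label{t:eth}
Fix $n\in\mathbb N$ and $\eps,D>0$. For $N$ large, every tensor $T$ of degree $n$ satisfies $\P(\Lambda_T>N^\eps\|T\|_*)\le N^{-D}$.
\end{theorem}

\begin{theorem}[Level repulsion]\label{t:rep}
For every $\eps>0$ there is $C>0$ such that, for all $1\le k<N$ and $x>0$,
\[
\P(\lambda_{k+1}-\lambda_k\le x\Delta_k)\le CN^\eps\big(x^2+N^{-1/2}\big).
\]
\end{theorem}

Finally, the exponent $1/2$ in Theorems~\ref{t:clt} and~\ref{t:univ} cannot be increased.

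\begin{proposition}\label{p:sharp}
Let $\beta=1$, and let $\kappa$ be the matrix with entries $N^{3/2}\E h_{ab}^3$ off the diagonal and zeros on it. Suppose that $\|\kappa\|_{\HS}\ge cN$, and take $A=\kappa$. For large $N$ there is an index $k$ with $|\E\widehat p_k|\ge c'N^{-1/2}$, and for this index the left side of \eqref{e:BE} is at least $N^{-1/2-\eps}$.
\end{proposition}

The signs of the third moments can be chosen so that $\|\kappa\|=O(\sqrt N)$. The two sides of \eqref{e:BE} then agree up to $N^{2\eps}$.

\subsection{Related Works}
Gaussianity of eigenvector entries was proved under moment matching conditions in \cite{KY,TV2}, and without them in \cite{BY} by means of the eigenvector moment flow. That flow and its extension in \cite{MY} underlie \cite{CES2,CES3,BL1}, as well as the joint normality of bulk overlaps in \cite{BC}. The edge result \cite{BCLX} uses two moment matching instead.

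The closest quantitative result is the recent work of Benigni and Lopatto \cite{BL3} on linear observables $\sqrt N\langle w,u_k\rangle$. They prove joint normality for all indices, with rate $N^{-c}$ in general. For entries with smooth densities they obtain the rate $N^{-1/2+\eps}$, also in Kolmogorov distance, and they show that this exponent is optimal. For Wigner matrices and smooth test functions, the case $n=1$ of Theorem~\ref{t:univ} gives that rate without any regularity of the entries. On the other hand, \cite{BL3} allows non-constant variances and a growing number of projections, which we do not treat.

For $n=1$, Theorem~\ref{t:eth} is isotropic delocalization \cite{BEKYY}. For $n=2$ it is the eigenstate thermalization bound of \cite{CES1,CES3,CEH}; see \cite{EHR} for more general ensembles. To our knowledge it is new for $n\ge3$. We use these higher degrees, and our proof does not rely on the known cases.

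Level repulsion was proved for smooth entries in \cite{ESY}, and with a weaker exponent for discrete entries in \cite{NTV,BL2}. In the bulk, a bound like Theorem~\ref{t:rep} is also accessible through Zhang's quantitative gap universality \cite{Zhang}, for laws supported on sufficiently many points.

Our method combines two classical tools. One is Stein's method with infinitesimal rotations, as developed for Haar measure in \cite{Meckes}. The other is the cumulant expansion \cite{KKP}, which also underlies the recent approach to eigenvalue universality through loop equations \cite{BH}. The smooth removal of small gaps follows an idea of Tao and Vu \cite{TV1}.

\subsection{Proof Strategy}
For a vector field $V$ on the space of self-adjoint matrices, set
\begin{equation}\label{e:delta}
\delta V=\Div V-\frac{\beta N}2\Tr(HV).
\end{equation}
For the Gaussian ensembles, $\E\,\delta V=0$. For a Wigner matrix, the variances of the off-diagonal entries cancel in the cumulant expansion of $\E\,\delta V$, whatever $V$ is. What remains is small when $V$ is small. We choose $V$ so that $\delta V$ is the quantity we want to estimate. Most of our fields are commutators $[X,H]$, which rotate the eigenvectors and fix the eigenvalues. There are four steps.
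\begin{enumerate}[leftmargin=*]
\item We take for $X$ the gradient of a smoothed version of $\Lambda_T^2$. Then $\delta V$ is a Laplacian on the orthogonal or unitary group, whose spectral gap is of order $N$. This gives a self-improving bound on $\Lambda_T$.
\item We take for $V$ the gradient of a regularized logarithm of the discriminant of nearby eigenvalues. Its divergence is essentially nonnegative and detects small gaps.
\item We rotate each $u_{k_i}$ to a random vector in the span of nearby eigenvectors, and then rotate that vector to an independent Gaussian one. The first field is small because nearby eigenvalues are close. The second is small because of the Gaussian average. The first rotation is there to remove the singularities caused by small gaps before the second is performed.
\item For \eqref{e:BE}, five integrations by parts turn an indicator function into a $C^4$ function, to which Theorem~\ref{t:univ} applies.
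\end{enumerate}

\subsection{Outline}
Section~\ref{s:prelim} collects deterministic estimates, and Section~\ref{s:ibp} bounds $\E\,\delta V$. Sections~\ref{s:eth}--\ref{s:clt} carry out the four steps. Appendix~\ref{s:app} proves \eqref{e:ipr} and Proposition~\ref{p:sharp}.

\section{Preliminaries}\label{s:prelim}

\subsection{Conventions}
We fix a small $\eps>0$, set $L=N^\eps$, and take $N$ large. We write $X\lesssim Y$ if $|X|\le C'L^CY$, where the exponent $C$ does not depend on $\eps$. Neither constant depends on $N$ or on the indices, tensors and test functions. Since $\eps$ is arbitrary, it suffices to prove our bounds up to such factors. An event is \emph{overwhelming} if its complement has probability at most $N^{-D}$ for every fixed $D$ and large $N$. We write $X\prec Y$ if $\{|X|\le N^{\eps'}Y\}$ is overwhelming for every $\eps'>0$.

Let $\mathcal H$ be the real vector space of self-adjoint matrices over $\F$. Let $\mathcal G$ be $\mathrm O(N)$ or $\mathrm U(N)$, and give its Lie algebra $\mathfrak g$ the inner product $\Re\Tr X^*Y$. Inner products on $\C^N$ are antilinear in the first argument. We write $G(z)=(H-z)^{-1}$ and $U=(u_1,\dots,u_N)$. The $r$-th derivative of a function $\Phi$ on $\mathcal H$ is $\nabla^r\Phi[B_1,\dots,B_r]$, and always $r\le4$.

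\subsection{Rigidity and Delocalization}
Define $\gamma_k\in[-2,2]$ by $\frac1{2\pi}\int_{-2}^{\gamma_k}\sqrt{4-x^2}\,\dd x=k/N$. The following is our only external input on Wigner matrices. It is due to Erd\H{o}s, Yau and Yin \cite{EYY}; see \cite{EKYY} and \cite[Section 2]{BGK} for versions under moment assumptions.

\begin{lemma}\label{l:input}
Uniformly in $k$, we have $|\lambda_k-\gamma_k|\prec\Delta_k$. Moreover, $\sup_u N\|u\|_\infty^2\prec1$, where $u$ ranges over the unit eigenvectors of $H$.
\end{lemma}

Let $\mathcal R$ be the overwhelming event on which $|\lambda_k-\gamma_k|\le L\Delta_k$, $N\|u\|_\infty^2\le L$ and $|h_{ab}|\le LN^{-1/2}$ for all $k,u,a,b$. Call a matrix in $\mathcal H$ \emph{regular} if $|\lambda_k-\gamma_k|\le2L\Delta_k$ and $N\|u\|_\infty^2\le L^5$ for all $k,u$.

The difference $\gamma_{k+1}-\gamma_k$ is comparable to $\Delta_k$, and $cN^{-1}\le\Delta_k\le N^{-2/3}$. Also $\Delta_l\ge c|i-j|^{-1/3}\Delta_i$ for $l$ between $i$ and $j$. Hence a regular matrix satisfies $\|H\|\le3$, $\lambda_{k+1}-\lambda_k\lesssim\Delta_k$, and
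\begin{equation}\label{e:far}
|\lambda_i-\lambda_j|\ge c\max\big(|i-j|/N,\ |i-j|^{2/3}\Delta_i\big)\qquad\text{if }|i-j|\ge L^2.
\end{equation}

\subsection{Derivatives in the Eigenbasis}
Given an eigenbasis of $H$, define for vectors and matrices
\[
\|v\|_1=\sum_i|\langle u_i,v\rangle|,\qquad\|M\|_1=\sum_{i,j}|\langle u_i,Mu_j\rangle|,\qquad\|M\|_{2,1}=\sum_j\|Mu_j\|\le\|M\|_1.
\]
For scalars, $\|\cdot\|_1$ is the modulus. Let $\mathcal B$ be the basis of $\mathcal H$ formed by the matrices $u_iu_i^*$ and $\zeta u_iu_j^*+\bar\zeta u_ju_i^*$, where $i<j$ and $\zeta\in\{1,\iu\}\cap\F$. For $\Phi$ defined near $H$, set
\[
[\Phi]_r=N^{-r}\sum_{B_1,\dots,B_r\in\mathcal B}\big\|\nabla^r\Phi[B_1,\dots,B_r]\big\|_1.
\]
Define $[\Phi]_r'$ in the same way with $\|\cdot\|_{2,1}$. The norms are submultiplicative, so $[\Phi\Psi]_r\le\sum_s\binom rs[\Phi]_s[\Psi]_{r-s}$. The same holds with primes on $\Phi\Psi$ and $\Psi$ if $\Phi$ is scalar. The chain rule can be applied term by term in the same way.

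An \emph{elementary matrix at $(a,b)$} is $Q=\zeta e_ae_b^*+\bar\zeta e_be_a^*$ with $\zeta\in\{1,\iu\}\cap\F$ if $a<b$, and $Q=e_ae_a^*$ if $a=b$. We have
\begin{equation}\label{e:cB}
Q=\sum_{B\in\mathcal B}c_B(a,b)B,
\end{equation}
where $c_B(a,b)$ is the real or imaginary part of some $\langle u_i,Qu_j\rangle$. Thus $c_B(a,b)$ is a bounded linear combination of products $u^\sharp(a)v^\sharp(b)$ with $u,v\in\{u_i,u_j\}$. At a regular matrix $c_B\lesssim N^{-1}$, so for elementary $Q_1,\dots,Q_r$,
\begin{equation}\label{e:elem}
\big\|\nabla^r\Phi[Q_1,\dots,Q_r]\big\|_1\lesssim[\Phi]_r.
\end{equation}
By \eqref{e:far} and $\nabla G[B]=-GBG$, at a regular matrix we also have
\begin{equation}\label{e:G}
\|G(z)\|_1\le CL^2\Big(N+\frac1{\operatorname{dist}(z,\operatorname{spec}H)}\Big),\qquad[G(z)]_r\le CN^{-r}\|G(z)\|_1^{r+1}.
\end{equation}
Finally, expanding arbitrary matrices $\varphi_j$ in the eigenbasis gives
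\begin{equation}\label{e:tens}
N^n\big|\big\langle T,(\varphi_1^\sharp\otimes\dots\otimes\varphi_n^\sharp)T\big\rangle\big|\le\Lambda_T(H)^2\prod_j\|\varphi_j\|_1.
\end{equation}
If $\varphi_j\ge v_jv_j^*$ for all $j$, the left side is at least $N^n|T(v_1,\dots,v_n)|^2$.

A \emph{neighbor} of $H$ is a matrix $H'$ obtained by multiplying one pair of entries $h_{ab},h_{ba}$ by a number in $[0,1]$. In particular $H$ is its own neighbor.

\begin{lemma}\label{l:nb}
On $\mathcal R$, every neighbor $H'$ is regular. It satisfies $\lambda_k(H')-\lambda_k(H)\lesssim N^{-3/2}$ for all $k$, and $\Lambda_T(H')\lesssim\Lambda_T(H)$ for all tensors of bounded degree.
\end{lemma}
\begin{proof}
Let $v$ be a unit eigenvector of $H'$ with eigenvalue $\lambda$, and let $z=\lambda+\iu/N$. In the eigenbasis of $H$, we have $\|G(z)\|_1\le L^3N$, and the entries of $H'-H$ are at most $2L^2N^{-3/2}$. The Neumann series shows that $\varphi=N^{-1}\Im(H'-z)^{-1}$ has $\|\varphi\|_1\le2L^3$. Since $\varphi\ge vv^*$, \eqref{e:tens} gives the bound on $\Lambda_T(H')$. For $T=e_a$ it gives $N|v(a)|^2\le2L^4$.

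The segment from $H$ to $H'$ consists of neighbors. Along it each eigenvalue is Lipschitz, and almost everywhere its derivative has the form $\langle v,(H'-H)v\rangle\lesssim N^{-3/2}$.
\end{proof}

\begin{lemma}\label{l:frame}
Let $H$ be regular, let $J$ be a set of indices with $|J|\lesssim1$, and let $0<\rho\le N^{-1}$. Suppose that $|\lambda_i-\lambda_l|\ge2\rho$ for $i\in J$ and $l\notin J$. Let $\mathcal C$ be the boundary of the union of the discs of radius $\rho$ about $\lambda_i$, $i\in J$. Then $\mathcal C$ has length $\lesssim\rho$, and $[G(z)]_r\lesssim\rho^{-1}(N\rho)^{-r}$ on $\mathcal C$.

The vectors $(u_i)_{i\in J}$ extend near $H$ to a smooth orthonormal basis of the spectral subspace of $J$, with $[u_i]_r\lesssim(N\rho)^{-r}$. If $J=\{i\}$, then also $[\lambda_i]_r\lesssim\rho(N\rho)^{-r}$ for $r\ge1$.
\end{lemma}
\begin{proof}
The bound on $G$ follows from \eqref{e:G}. So the spectral projection $P=-\frac1{2\pi\iu}\oint_{\mathcal C}G(z)\,\dd z$ has $[P]_r\lesssim(N\rho)^{-r}$. Let $U_J$ be the fixed matrix with columns $u_i(H)$, $i\in J$. Take as basis the columns of $PU_J(U_J^*PU_J)^{-1/2}$, and note that $U_J^*PU_J=I$ at $H$. For $J=\{i\}$, use
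\[
\lambda_i-\lambda_i(H)=-\frac1{2\pi\iu}\oint_{\mathcal C}\big(z-\lambda_i(H)\big)\Tr G(z)\,\dd z.\qedhere
\]
\end{proof}

\subsection{Cutoffs}
Fix a smooth nonincreasing $\chi$ that equals $1$ on $(-\infty,\frac14]$ and $0$ on $[\frac12,\infty)$. For $\ell>0$, let
\[
\tau(E,\ell)=\ell\Im\Tr G(E+\iu\ell)=\sum_l\frac{\ell^2}{(\lambda_l-E)^2+\ell^2}.
\]
At a regular matrix, for bounded $j$,
\begin{equation}\label{e:tau}
[\partial_E^j\tau]_r\lesssim\tau\,\ell^{-j}\Big(1+\frac1{N\ell}\Big)^r.
\end{equation}
Indeed, for $r\ge1$ the derivative $\nabla^r\Tr G^{j+1}$ is a sum of traces $\Tr(G^{j_1}B_1\cdots G^{j_r}B_r)$ with all $j_s\ge1$ and $\sum_sj_s=j+r+1$. One factor has $j_s\ge2$, and for it we use $\|G^{j_s}\|_1\le\tau\ell^{-j_s}$. For the others we use $\|G^{j_s}\|_1\le\ell^{1-j_s}\|G\|_1$ and \eqref{e:G}. The case $r=0$ is immediate.

The first cutoff removes small gaps. For a deterministic set $J$ with $|J|\lesssim1$, let
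\[
\sep_J=\min_{i\in J,\ l\ne i}|\lambda_l-\lambda_i|,\qquad\vartheta_{J,\ell}=\chi\Big(\sum_{i\in J}\big(\tau(\lambda_i,\ell)-1\big)\Big).
\]

\begin{lemma}\label{l:gapcut}
The function $\vartheta=\vartheta_{J,\ell}$ is smooth on $\mathcal H$, nonincreasing in $\ell$, and supported in $\{\sep_J\ge\ell\}$. Near a regular matrix it is identically $1$ unless $\sep_J\lesssim\ell$. At regular matrices in its support, $[\vartheta]_r\lesssim(1+(N\sep_J)^{-1})^r$.
\end{lemma}
\begin{proof}
If $\sep_J<\ell$, the argument of $\chi$ exceeds $\frac12$. So the $\lambda_i$ with $i\in J$ are simple on the support, and $\vartheta$ is smooth. At a regular matrix, \eqref{e:far} and $\sep_J\lesssim\Delta_i$ give
\begin{equation}\label{e:invsq}
\sum_{l\ne i}(\lambda_l-\lambda_i)^{-2}\lesssim\sep_J^{-2},\qquad i\in J.
\end{equation}
This proves the second claim. Where $\vartheta$ is not locally constant, we have $\ell\le\sep_J\lesssim\ell$ and $\tau(\lambda_i,\ell)\le\frac32$. There we combine \eqref{e:tau} with the bound on $[\lambda_i]_r$ from Lemma~\ref{l:frame}, taking $\rho=\min(N^{-1},\ell/2)$.
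\end{proof}

The second cutoff selects spectral windows whose endpoints avoid the spectrum. Fix indices $k_1,\dots,k_m$ and set $\ell_i=L^{-5}\Delta_{k_i}$. A \emph{choice of windows} $\mathbf E$ consists of intervals $[E_i^-,E_i^+]$, $1\le i\le m$, with
\[
E_i^\pm\in\big\{\gamma_{k_i}\pm(4L+jL^{-3})\Delta_{k_i}:j\in\llbracket0,L^3\rrbracket\big\}.
\]
The number of choices is $\lesssim1$; order them arbitrarily. Let $\one_{\mathbf E}$ indicate that, for each $i$, the $i$-th window contains $\lambda_{k_i}$ and no $\lambda_l$ with $|l-k_i|\ge L^2$. Set
\[
\chi_{\mathbf E}=\prod_{i,\pm}\chi\big(\tau(E_i^\pm,\ell_i)\big),\qquad\omega_{\mathbf E}=\one_{\mathbf E}\,\chi_{\mathbf E}\prod_{\mathbf E'<\mathbf E}(1-\chi_{\mathbf E'}).
\]

\begin{lemma}\label{l:window}
Each $\omega_{\mathbf E}$ is smooth on $\mathcal H$, and on its support
\begin{equation}\label{e:end}
\sum_l(\lambda_l-E_i^\pm)^{-2}\le\ell_i^{-2}.
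\end{equation}
At a regular matrix, $\sum_{\mathbf E}\omega_{\mathbf E}=1$ and $[\omega_{\mathbf E}]_r\lesssim1$.
\end{lemma}
\begin{proof}
If $\tau(E,\ell)\le\frac12$, then $|\lambda_l-E|\ge\ell$ for all $l$, and \eqref{e:end} follows. So $\one_{\mathbf E}$ is locally constant on the support of $\chi_{\mathbf E}$, and $\omega_{\mathbf E}$ is smooth. The derivative bound follows from \eqref{e:tau}, since $(N\ell_i)^{-1}\lesssim1$.

Let $H$ be regular. Then $\one_{\mathbf E}=1$ by \eqref{e:far}. Each endpoint has about $L^3$ candidates, spaced by $L^{-3}\Delta_{k_i}$. One of them is at distance at least $L^{-3}\Delta_{k_i}/3$ from the $O(L^2)$ eigenvalues with $|l-k_i|<L^2$. For this candidate, \eqref{e:far} gives $\tau\le CL^{-2}$. Hence $\chi_{\mathbf E}=1$ for some $\mathbf E$, and $\sum_{\mathbf E}\omega_{\mathbf E}=1-\prod_{\mathbf E}(1-\chi_{\mathbf E})=1$.
\end{proof}

\section{Integration by Parts}\label{s:ibp}

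We first compute \eqref{e:delta} for fields that rotate the eigenbasis. We use Weyl's formula: under $H=U\boldsymbol\lambda U^*$, Lebesgue measure on $\mathcal H$ is proportional to $\prod_{i<l}|\lambda_i-\lambda_l|^\beta\,\dd\boldsymbol\lambda\,\dd U$, where $\dd U$ is Haar measure.

\begin{lemma}\label{l:rot}
Let $V$ be a $C^1$ vector field. Suppose that for every simple spectrum $\boldsymbol\lambda$ there is a random pair $(X,\Phi)\in\mathfrak g\times C^1(\mathcal G)$, with finite second moments, such that
\[
V(H)=\E_{X,\Phi}\big[\Phi(U)\,[UXU^*,H]\big]\qquad\text{whenever }H=U\boldsymbol\lambda U^*.
\]
Suppose that $\Psi(H)=\E_{X,\Phi}\frac{\dd}{\dd s}\Phi(Ue^{sX})|_{s=0}$ does not depend on the choice of $U$ and extends continuously to $\mathcal H$. Then $\delta V=\Psi$.
\end{lemma}
\begin{proof}
Clearly $\Tr(HV)=0$. Let $\psi$ be a test function supported on matrices with simple spectrum. Then
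\[
\nabla\psi[V]=\E_{X,\Phi}\Big[\Phi(U)\frac{\dd}{\dd s}\psi\big(Ue^{sX}\boldsymbol\lambda e^{-sX}U^*\big)\Big|_{s=0}\Big].
\]
Weyl's formula and the right invariance of $\dd U$ give $\int\nabla\psi[V]\,\dd H=-\int\psi\Psi\,\dd H$. So $\Div V=\Psi$ on a dense set, and hence everywhere.
\end{proof}

Call a $C^4$ map on $\mathcal H$ \emph{tame} if it and its derivatives up to order $4$ are bounded by $(N+\|H\|)^C$ for some fixed $C$. Tame quantities contribute $O(N^{-D})$ to expectations off an overwhelming event, and we discard such contributions without comment. Every field below is tame, because its cutoffs keep all contours at distance at least $N^{-2}$ from the spectrum.

Let $V^{(r)}_{ab}$ be the maximum of $|\nabla^rV[Q_1,\dots,Q_r]_{ab}|$ over elementary matrices at $(a,b)$. In the next statement, $\sup$ is taken over the neighbors of $H$.

\begin{proposition}\label{p:ibp}
Let $\Omega\subset\mathcal R$ be overwhelming, and fix $D>0$.
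\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $M\colon\mathcal H\to\F^{N\times N}$ is tame and $V=[M-M^*,H]$, then
\[
\E\,\delta V\lesssim N^{1/2}\,\E\Big[\one_\Omega\sup\sum_{r\le4}[M]_r'\Big]+N^{-D}.
\]
\item The bound in \textup{(a)} holds without the factor $N^{1/2}$.
\item For every tame vector field $V$,
\[
\E\,\delta V\lesssim\E\Big[\one_\Omega\Big(\sup\sum_{r\le2}[V]_r+\frac1N\sum_{a<b}\sup V_{ab}^{(3)}\Big)\Big]+N^{-D}.
\]
On $\Omega$, the sum over $a<b$, divided by $N$, is $\lesssim\sup\,[V]_3$.
\end{enumerate}
\end{proposition}

The proofs of (b) and (c) use Theorem~\ref{t:eth}. The proof of that theorem uses only (a).

\begin{proof}
\emph{Expansion.} Let $\xi$ be a centered random vector in $\R$ or $\R^2$ with bounded moments and cumulants $\kappa_\alpha$. For $\psi\in C^R$,
\[
\E[\xi_j\psi(\xi)]=\sum_{1\le|\alpha|<R}\frac{\kappa_{\alpha+e_j}}{\alpha!}\E\,\partial^\alpha\psi(\xi)+O\Big(\E\Big[(1+|\xi|)^{R+1}\sup_{0\le s\le1}|\nabla^R\psi(s\xi)|\Big]\Big).
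\]
Indeed, the formula is exact for polynomials of degree less than $R$, and the general case follows by Taylor expansion at $0$. Apply it with $\xi=\sqrt Nh_{ab}$ to each term of
\[
\frac{\beta N}2\Tr(HV)=\beta N\sum_{a<b}\Re(\bar h_{ab}V_{ab})+\frac{\beta N}2\sum_ah_{aa}V_{aa}.
\]
A term of order $r=|\alpha|$ is $N^{(1-r)/2}$ times a bounded deterministic coefficient times the real or imaginary part of $\nabla^rV[Q_1,\dots,Q_r]_{ab}$, evaluated at $H$. On $\Omega$, the remainder is $\lesssim N^{(1-R)/2}\sup V_{ab}^{(R)}$.

For $a<b$, the terms of order one cancel the corresponding part of $\Div V$ exactly. For $a=b$, we bound that part of $\Div V$ by $V^{(1)}_{aa}$.

\emph{Structure of the terms.} Work at a regular matrix. In cases (a) and (b), put $\mathcal S=\sum_{r\le4}[M]'_r$, and note that $V=(MH-HM)+(MH-HM)^*$. We differentiate, expand the $Q_s$ acting on $M$ by \eqref{e:cB}, and write each matrix $Y=\nabla^sM[B_1,\dots,B_s]$ as $\sum_j(Yu_j)u_j^*$. This expresses $\nabla^rV[Q_1,\dots,Q_r]_{ab}$ as a sum of terms
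\begin{equation}\label{e:terms}
v(a)\,u^\sharp(b)\prod_{s=1}^rc_{B_s}(a,b)\qquad\text{and}\qquad v(a)\,u^\sharp(a)\prod_{s=1}^{r-1}c_{B_s}(a,b),
\end{equation}
and of such terms with $a$ and $b$ exchanged in the first two factors. The second kind arises when a derivative falls on the explicit factor $H$. Here $u$ is an eigenvector, and $v,u,B_s$ do not depend on the position $(a,b)$. Since $\|H\|\le3$, the sum of $\|v\|$ is at most $CN^r\mathcal S$ over terms of the first kind and $CN^{r-1}\mathcal S$ over terms of the second kind. Delocalization and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:three}
V_{ab}^{(r)}\lesssim N^{-1/2}\mathcal S,\qquad\sum_aV_{aa}^{(r)}\lesssim\mathcal S,\qquad\sum_{a<b}V_{ab}^{(r)}\lesssim N\mathcal S.
\end{equation}
In case (c), put $\mathcal S=\sum_{r\le2}[V]_r$. For $r\le2$ the same description holds, with terms of the first kind only. Moreover, \eqref{e:elem} and delocalization give $V_{ab}^{(r)}\lesssim N^{-1}[V]_r$ for all $r$, which proves the last assertion of (c).

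\emph{Terms other than order two.} In cases (a) and (b), take $R=4$ off the diagonal and $R=2$ on it. By the first bound in \eqref{e:three}, the remainders sum to $\lesssim\sup\mathcal S$. By the other two bounds, the diagonal terms of order one and the off-diagonal terms of order three sum to $\lesssim\mathcal S$.

In case (c), take $R=3$ off the diagonal and $R=1$ on it. The off-diagonal remainders appear in the statement, and the diagonal contributes $\lesssim\sup\,[V]_1$.

\emph{Terms of order two.} There remain boundedly many sums
\begin{equation}\label{e:third}
N^{-1/2}\sum_{a,b}\kappa_{ab}\,\nabla^2V[Q_1,Q_2]_{ab},
\end{equation}
with $\kappa_{ab}$ bounded, deterministic, and zero unless $a<b$. By \eqref{e:three} they are $\lesssim N^{1/2}\mathcal S$. This proves (a).

For (b) and (c), insert \eqref{e:terms} with $r=2$. The index $a$ then occurs in $v$ and in two eigenvector entries. The index $b$ occurs in three eigenvector entries for the first kind, and in one for the second. The tensors $\sum_b\kappa_{ab}e_b^{\otimes3}$ and $\sum_b\kappa_{ab}e_b$ have $\|\cdot\|_*\le C\sqrt N$. By Theorem~\ref{t:eth}, on an overwhelming event the sum over $b$ is $\lesssim N^{-1}$ for the first kind and $\lesssim1$ for the second, for all $a$ and all eigenvectors. The sum over $a$ contributes a factor $\lesssim N^{-1/2}\|v\|$. The terms with $a$ and $b$ exchanged are symmetric. Hence \eqref{e:third} is
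\[
\lesssim N^{-1/2}\cdot N^{-1/2}\big(N^{-1}\cdot N^2+N\big)\mathcal S\lesssim\mathcal S.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{t:eth}}\label{s:eth}

We argue by induction on $n$, the case $n=0$ being trivial. Let $\|T\|_*=1$. Let $T^{j,c}$ be the tensor of degree $n-1$ obtained by setting the $j$-th index equal to $c$. Then $\sum_c\|T^{j,c}\|_*^2\le C$. By the induction hypothesis, Lemma~\ref{l:nb} and the Cauchy--Schwarz inequality, the following holds on an overwhelming event. For every neighbor of $H$, all its unit eigenvectors $v_i$, and all $w\in\F^N$,
\begin{equation}\label{e:slice}
N^{n/2}T(v_1,\dots,v_{j-1},w,v_{j+1},\dots,v_n)\lesssim\sqrt N\,\|w\|.
\end{equation}
In particular $\Lambda_T\prec\sqrt N$. By iteration, it suffices to prove that for deterministic $\Xi\in[1,\sqrt N]$,
\begin{equation}\label{e:boot}
\Lambda_T\prec\Xi\quad\Longrightarrow\quad\Lambda_T\prec\Xi^{9/10}.
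\end{equation}
We work on an overwhelming event $\Omega\subset\mathcal R$ on which \eqref{e:slice} holds, $\Lambda_T\lesssim\Xi$ at all neighbors, and $\Lambda_{T'}\lesssim1$ for every contraction $T'$ of $T$.

Fix $E_1,\dots,E_n\in[-3,3]$, and set $\varphi_j=N^{-1}\Im G(E_j+\iu/N)$. Define
\[
Z=N^n\big\langle T,(\varphi_1^\sharp\otimes\dots\otimes\varphi_n^\sharp)T\big\rangle=\sum_{\mathbf i}\varphi_{\mathbf i}|t_{\mathbf i}|^2,
\]
where $t_{\mathbf i}=N^{n/2}T(u_{i_1},\dots,u_{i_n})$ and $\varphi_{\mathbf i}=\prod_j\langle u_{i_j},\varphi_ju_{i_j}\rangle$. By \eqref{e:G} and \eqref{e:tens}, at all neighbors
\begin{equation}\label{e:Z}
[\varphi_j]_r\lesssim1,\qquad\sum_{\mathbf i}\varphi_{\mathbf i}\lesssim1,\qquad[Z]_r\lesssim\Xi^2.
\end{equation}

\emph{The Laplacian of $Z$.} Let $(X_\alpha)$ be an orthonormal basis of $\mathfrak g$, and let $\partial_\alpha$ be the derivative along $s\mapsto e^{sX_\alpha}He^{-sX_\alpha}$. It fixes the weights $\varphi_{\mathbf i}$ and moves $u_i$ with velocity $X_\alpha u_i$. For a unit vector $u$, Bessel's inequality gives $\sum_\alpha(\Re\langle v,X_\alpha u\rangle)^2\le\|v\|^2$. Hence \eqref{e:slice} implies $\sum_\alpha|\partial_\alpha t_{\mathbf i}|^2\lesssim N$.

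A computation in the standard basis of $\mathfrak g$ gives $\sum_\alpha X_\alpha^2=-c_NI$, with $c_N=(N-1)/2$ for $\beta=1$ and $c_N=N$ for $\beta=2$. With $\mathsf I=\sum_ce_c\otimes e_c$, it also gives
\begin{align*}
\beta=1:&\quad\sum_\alpha X_\alpha u\otimes X_\alpha v=\tfrac12\langle u,v\rangle\mathsf I-\tfrac12\,v\otimes u,\\
\beta=2:&\quad\sum_\alpha X_\alpha u\otimes X_\alpha v=-v\otimes u,\qquad\sum_\alpha X_\alpha u\otimes\overline{X_\alpha v}=\langle v,u\rangle\mathsf I.
\end{align*}
So in $\sum_\alpha\partial_\alpha^2t_{\mathbf i}$, two derivatives on the same slot produce $-c_Nt_{\mathbf i}$. Derivatives on different slots either exchange two eigenvectors, giving a term $\lesssim\Xi$, or contract the two slots, giving a term $\lesssim N$. Therefore $\sum_\alpha\partial_\alpha^2t_{\mathbf i}+nc_Nt_{\mathbf i}\lesssim N$, and
\begin{equation}\label{e:lap}
\sum_\alpha\partial_\alpha^2Z+2nc_NZ\lesssim N\Xi,\qquad\sum_\alpha(\partial_\alpha Z)^2\lesssim N\Xi^2.
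\end{equation}

\emph{The gradient of $Z$.} Define $M\in\F^{N\times N}$ by requiring that, for all $X\in\F^{N\times N}$,
\[
\Re\Tr(M^*X)=2N^n\sum_j\Re\big\langle T,\big(\varphi_1^\sharp\otimes\dots\otimes(X\varphi_j)^\sharp\otimes\dots\otimes\varphi_n^\sharp\big)T\big\rangle.
\]
For $X=X_\alpha$ the right side is $\partial_\alpha Z$, so $\sum_\alpha(\partial_\alpha Z)X_\alpha=\frac12(M-M^*)$.

The matrix $M$ is a fixed real multilinear function of $\varphi_1,\dots,\varphi_n$. Replace each $\varphi_l$ by $\zeta_lu_{i_l}u_{i_l'}^*$ with $|\zeta_l|=1$. By \eqref{e:slice}, the $j$-th summand becomes a real linear functional of $Xu_{i_j}$ of norm $\lesssim\Xi\sqrt N$. It thus contributes to $M$ a matrix $vu_{i_j}^*$ with $\|v\|\lesssim\Xi\sqrt N$. With \eqref{e:Z}, this shows that $[M]_r'\lesssim\Xi\sqrt N$ at all neighbors.

\emph{Moments.} Fix an integer $P\ge6$; the powers of $L$ hidden in $\lesssim$ will not depend on $P$. Let
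\[
V=\tfrac12Z^{P-1}[M-M^*,H]=\sum_\alpha Z^{P-1}(\partial_\alpha Z)\,[X_\alpha,H].
\]
Each linear field $[X_\alpha,H]$ is divergence free and orthogonal to $H$. Hence
\begin{equation}\label{e:dVZ}
\delta V=Z^{P-1}\sum_\alpha\partial_\alpha^2Z+(P-1)Z^{P-2}\sum_\alpha(\partial_\alpha Z)^2.
\end{equation}
By \eqref{e:Z}, at every neighbor $[Z^{P-1}M]_r'\lesssim\sqrt N\,\Xi^9Z^{P-5}$. By \eqref{e:elem}, $Z(H')-Z(H)\lesssim N^{-1/2}\Xi^2\le\Xi$. So Proposition~\ref{p:ibp}(a) gives
\[
\E\,\delta V\lesssim N\Xi^9\,\E(Z+L^C\Xi)^{P-5}.
\]
Insert \eqref{e:lap} into \eqref{e:dVZ}, use $Z\lesssim\Xi^2$, and divide by $2nc_N$. We obtain
\[
\E Z^P\lesssim\Xi^9\,\E(Z+L^C\Xi)^{P-5}.
\]
H\"older's inequality yields $(\E Z^P)^{1/P}\lesssim\Xi^{9/5}$. Since $P$ and $\eps$ are arbitrary, $Z\prec\Xi^{9/5}$.

Finally, let each $E_j$ range over $N^{-1}\mathbb Z\cap[-3,3]$. On $\mathcal R$, every unit eigenvector $v$ satisfies $vv^*\le2\varphi_j$ for some choice of $E_j$. By the remark after \eqref{e:tens}, $\Lambda_T^2\le2^n\max Z$. A union bound proves \eqref{e:boot}.\qed

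\section{Proof of Theorem~\ref{t:rep}}\label{s:rep}

We may assume $N^{-1/4}\le x\le1$. Put $\Delta=\Delta_k$, $\eta=x\Delta$ and $\phi(s)=s/(s^2+\eta^2)$. Use the windows of Lemma~\ref{l:window} with $m=1$ and $k_1=k$, and fix one weight $\omega=\omega_{\mathbf E}$. Let $J$ be the set of indices of the eigenvalues in the window. On the support of $\omega$ it is locally constant, and $|J|\lesssim1$. At a regular matrix it contains $k$ and $k+1$. Define
\[
V=\omega\sum_{i\in J}v_i\,u_iu_i^*,\qquad v_i=\sum_{l\in J}\phi(\lambda_i-\lambda_l).
\]

\emph{Upper bound.} Take the contour of Lemma~\ref{l:frame} with $\rho=\min(N^{-1},\ell_1,\eta/4)$. Then
\[
V=\frac\omega{(2\pi\iu)^2}\oint_{\mathcal C}\oint_{\mathcal C}\phi(z-w)\,G(z)\Tr G(w)\,\dd z\,\dd w,
\]
and $|\phi(z-w)|\le2/\eta$ on the contours. So $V$ is smooth, and $[V]_r\lesssim\eta^{-1}(N\rho)^{-r}$ at regular matrices. Proposition~\ref{p:ibp}(c) gives
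\begin{equation}\label{e:repup}
\E\,\delta V\lesssim\eta^{-1}+N^{-3}\eta^{-4}.
\end{equation}

\emph{Lower bound.} By Weyl's formula, a field $\sum_i\tilde v_i(\boldsymbol\lambda)u_iu_i^*$ has divergence $\sum_i\partial_{\lambda_i}\tilde v_i+\beta\sum_{i\ne l}\tilde v_i/(\lambda_i-\lambda_l)$ at a simple spectrum. Thus, with all indices in $J$,
\begin{equation}\label{e:disc}
\delta V=\omega\sum_{i\ne l}\Big(\phi'(\lambda_i-\lambda_l)+\beta\frac{\phi(\lambda_i-\lambda_l)}{\lambda_i-\lambda_l}\Big)+\beta\omega\sum_{i,j,l\text{ distinct}}\frac{\phi(\lambda_i-\lambda_j)}{\lambda_i-\lambda_l}+\sum_iv_i\,b(\lambda_i),
\end{equation}
where
\[
b(\lambda)=\beta\omega\Big(\sum_{l\notin J}\frac1{\lambda-\lambda_l}-\frac{N\lambda}2\Big)+\sum_E\frac{\partial\omega}{\partial\tau(E,\ell_1)}\,\frac{\dd}{\dd\lambda}\frac{\ell_1^2}{(\lambda-E)^2+\ell_1^2}.
\]
The last sum runs over the candidate endpoints $E$ that enter $\omega$.

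Since $\beta\ge1$ and $\phi'(s)+\phi(s)/s=2\eta^2/(s^2+\eta^2)^2$, the first sum in \eqref{e:disc} has positive terms. A pair at distance at most $\eta$ contributes at least $\eta^{-2}$.

For the second sum, use
\[
\frac{\phi(s)-\phi(s')}{s-s'}=\frac{\eta^2-ss'}{(s^2+\eta^2)(s'^2+\eta^2)}.
\]
Let three eigenvalues have cyclic differences $s_1,s_2,s_3$, so that $s_1+s_2+s_3=0$. Their six orderings add up to
\[
\frac{3\eta^4+\frac12\eta^2(s_1^2+s_2^2+s_3^2)}{(s_1^2+\eta^2)(s_2^2+\eta^2)(s_3^2+\eta^2)}\ge0.
\]

The third sum equals $\frac12\sum_{i,l}\phi(\lambda_i-\lambda_l)(b(\lambda_i)-b(\lambda_l))$, and $|s\phi(s)|\le1$. By \eqref{e:end} and $N\le\Delta^{-2}$, we have $b'\lesssim\Delta^{-2}$ on the window. So this sum is $\lesssim\Delta^{-2}$.

These bounds extend by continuity to multiple eigenvalues. We combine them with \eqref{e:repup} and sum over $\mathbf E$, obtaining
\[
\P(\lambda_{k+1}-\lambda_k\le\eta)\lesssim\eta^2\Delta^{-2}+\eta+N^{-3}\eta^{-2}\lesssim x^2+xN^{-2/3}+N^{-1}x^{-2}.
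\]
For $x\ge N^{-1/4}$ this is $\lesssim x^2$.\qed

\section{Two Rotations and the Proof of Theorem~\ref{t:univ}}\label{s:univ}

For $Y\in\F^{N\times m}$, let $F(Y)=f(t(\sqrt NY))$. By Theorem~\ref{t:eth} and Lemma~\ref{l:nb}, there is an overwhelming event $\Omega\subset\mathcal R$ on which $\Lambda_T\lesssim1$ at all neighbors, for each tensor $T$ occurring in $t$. There, for $T$ of degree $n$ and arbitrary vectors,
\begin{equation}\label{e:l1}
N^{n/2}T(v_1,\dots,v_n)\lesssim\prod_j\|v_j\|_1.
\end{equation}

Fix a choice of windows for $k_1,\dots,k_m$, with weight $\omega$. The endpoints cut the union of the windows into $\nu<2m$ intervals, which we call blocks. Assign to the $j$-th block the scale $\Delta_{(j)}=\Delta_{k_i}$ of some window that contains it, and number the blocks so that $\Delta_{(1)}\le\dots\le\Delta_{(\nu)}$. Let $J_j$ be the set of indices of the eigenvalues in the $j$-th block. On the support of $\omega$, these sets are locally constant, have size $\lesssim1$, and cover $k_1,\dots,k_m$. By \eqref{e:end}, Lemma~\ref{l:frame} applies to each of them with $\rho=\rho_0:=\min(N^{-1},\ell_1,\dots,\ell_m)$, and $(N\rho_0)^{-1}\lesssim1$.

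For $0\le j\le\nu$, let $O_j\in\mathcal G$ be block diagonal, with independent Haar blocks on $J_1,\dots,J_j$ and independent uniform signs or phases on the remaining indices. Set $\mathsf e=(e_{k_1},\dots,e_{k_m})$ and
\[
W_j=UO_j\mathsf e,\qquad Y=N^{-1/2}(g_1,\dots,g_m).
\]
Given $H$, the frame $W_0$ has the law of $(\sigma_1u_{k_1},\dots,\sigma_mu_{k_m})$. Theorem~\ref{t:univ} follows from the next two lemmas by summing over $j$ and over the choices of windows.

\begin{lemma}[Local rotation]\label{l:local}
For $1\le j\le\nu$, we have $\E\big[\omega\,(F(W_j)-F(W_{j-1}))\big]\lesssim N^{-1/2}$.
\end{lemma}
\begin{proof}
Let $\Delta=\Delta_{(j)}$ and $x_0=N^{-1/4}$. Let $J$ be the set of indices within $L^2$ of some $k_i$ with $\Delta_{k_i}\ge\Delta$. On the support of $\omega$, it contains $J_j,\dots,J_\nu$; this is the reason for our ordering of the blocks. Theorem~\ref{t:rep} and a union bound give
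\begin{equation}\label{e:sJ}
\P(\sep_J\le x\Delta)\lesssim x^2,\qquad x\ge x_0.
\end{equation}
By \eqref{e:l1} and Lemma~\ref{l:gapcut}, we may therefore insert $\vartheta=\vartheta_{J,x_0\Delta}$ into the expectation at a cost $\lesssim N^{-1/2}$.

Write $O=O_{j-1}$. Let $X\in\mathfrak g$ be independent of $O$ and supported on $J_j\times J_j$, with $\|X\|\le\pi$ and with $e^X$ Haar distributed on the special orthogonal or the unitary group of that block. Then $Oe^X$ has the law of $O_j$. For $s\in[0,1]$, define
\[
\Gamma(s)=\omega\vartheta\,\E_{O,X}F(UOe^{sX}\mathsf e),\qquad V=\omega\vartheta\,\E_{O,X}\Big[F(UOe^{sX}\mathsf e)\sum_{i,l\in J_j}(OXO^*)_{il}(\lambda_l-\lambda_i)u_iu_l^*\Big].
\]
The sum over $i,l$ equals $[UOXO^*U^*,H]$. Because of the average over $O$, neither $\Gamma$ nor $V$ depends on the phases of the eigenvectors, or on the orthonormal bases used for the spectral subspaces of $J_1,\dots,J_{j-1}$. The eigenvalues indexed by $J_j,\dots,J_\nu$ are simple on the support of $\omega\vartheta$. So $\Gamma$ and $V$ are $C^4$ functions of $H$, and we may differentiate them using the bases of Lemma~\ref{l:frame}. Lemma~\ref{l:rot}, with generator $OXO^*$, gives $\delta V=\Gamma'(s)$.

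Work at a neighbor on $\Omega$, and apply Lemma~\ref{l:frame} with $\rho=\min(\rho_0,\sep_J/2)$. By \eqref{e:l1} and the chain rule, $[F(UOe^{sX}\mathsf e)]_r\lesssim(N\rho)^{-r}$. For $i,l\in J_j$, we have $[\lambda_l-\lambda_i]_r\lesssim\Delta(N\rho)^{-r}$, since the block has length $\lesssim\Delta$ and $\rho\le C\Delta$. With Lemmas~\ref{l:gapcut} and~\ref{l:window}, this gives
\[
[V]_r\lesssim\Delta\Big(1+\frac1{N\sep_J}\Big)^r\one(\sep_J\ge x_0\Delta).
\]
Passing from a neighbor to $H$ changes $\sep_J$ by $\lesssim N^{-3/2}$, which is much smaller than $x_0\Delta$. By \eqref{e:sJ}, $\E\max(\sep_J/\Delta,x_0)^{-3}\lesssim x_0^{-1}$. Proposition~\ref{p:ibp}(c) now yields
\[
\E\,\Gamma'(s)\lesssim\Delta+\Delta(N\Delta)^{-3}x_0^{-1}\lesssim N^{-2/3}+N^{-3/4}.
\]
It remains to integrate over $s\in[0,1]$.
\end{proof}

\begin{lemma}[Global rotation]\label{l:global}
We have $\E\big[\omega\,(F(W_\nu)-F(Y))\big]\lesssim N^{-1/2}$.
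\end{lemma}
\begin{proof}
Write $W=W_\nu$, and let $w_i$ and $y_i$ be the columns of $W$ and $Y$. For $s\in[0,\pi/2]$, set $Y_s=(\cos s)W+(\sin s)Y$. Let $\E'$ be the expectation over $O_\nu$ and $Y$, and define
\[
M=\omega\,\E'\big[F(Y_s)\,YW^*\big],\qquad V=[M-M^*,H].
\]
We may compute $W$ using any orthonormal bases of the spectral subspaces of the blocks. With those of Lemma~\ref{l:frame}, $[w_i]_r\lesssim1$ at regular matrices. No gap inside a block plays a role now.

We need a version of \eqref{e:l1} with Gaussian arguments. If each $v_j$ is either a fixed vector or a column of $Y$, then for fixed even $P$,
\begin{equation}\label{e:wick}
\big(\E_Y|N^{n/2}T(v_1,\dots,v_n)|^P\big)^{1/P}\lesssim\prod_{v_j\text{ fixed}}\|v_j\|_1.
\end{equation}
To see this, expand in the eigenbasis, where the coordinates of $Y$ are independent Gaussians of variance $N^{-1}$. If $n'$ slots are Gaussian, only $O(N^{Pn'/2})$ monomials in these coordinates have nonzero mean, and each mean is $O(N^{-Pn'/2})$. The coefficients are controlled by \eqref{e:l1}.

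The law of $U^*Y$ does not depend on $U$. So Lemma~\ref{l:rot} applies with generator $U^*XU$, where $X=YW^*-WY^*$, and it gives $\delta V=\omega\,\E'\,\nabla F(Y_s)[XY_s]$. Moreover,
\[
XY_s-\partial_sY_s=-(\cos s)W(Y^*W)+(\sin s)Y(W^*Y)-(\sin s)W(Y^*Y-I).
\]
The three $m\times m$ matrices in parentheses are $O(N^{-1/2})$ in $L^2$. By \eqref{e:wick} and H\"older's inequality, on $\Omega$,
\begin{equation}\label{e:ds}
\delta V-\omega\,\partial_s\E'F(Y_s)\lesssim N^{-1/2}.
\end{equation}

It remains to bound $M$. We differentiate in $H$ with $Y$ fixed. The chain rule, \eqref{e:wick} and H\"older's inequality give, at all neighbors,
\[
N^{-r}\sum_{B_1,\dots,B_r\in\mathcal B}\Big(\E_Y\big|\nabla^r\big(\omega F(Y_s)\big)[B_1,\dots,B_r]\big|^2\Big)^{1/2}\lesssim1.
\]
For any scalar function $\Psi$ of $Y$, Bessel's inequality gives
\[
\big\|\E_Y[\Psi\,y_i]\big\|\le N^{-1/2}\big(\E_Y|\Psi|^2\big)^{1/2}.
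\]
Since $YW^*=\sum_iy_iw_i^*$ and $\|vw^*\|_{2,1}=\|v\|\,\|w\|_1$, we conclude that $[M]_r'\lesssim N^{-1/2}$. Proposition~\ref{p:ibp}(b) gives $\E\,\delta V\lesssim N^{-1/2}$. Now integrate \eqref{e:ds} over $s\in[0,\pi/2]$.
\end{proof}

\section{Proof of Theorem~\ref{t:clt}}\label{s:clt}

\subsection{Reductions}
Normalize $\|A\|_{\HS}=1$, and let $\alpha_1,\dots,\alpha_N$ be the eigenvalues of $A$. For a standard Gaussian vector $g$, the variable $\sqrt{\beta/2}\,\langle g,Ag\rangle$ has the law of
\[
\mathcal N_A=\sqrt{\beta/2}\sum_a\alpha_a\big(|g(a)|^2-1\big).
\]
This is a sum of independent centered variables, with total variance $1$. By the classical Berry--Esseen theorem, its Kolmogorov distance to $\mathcal N$ is at most $C\sum_a|\alpha_a|^3\le C\|A\|$.

If $\widehat p_k\to\mathcal N$, then $\mathcal N_A\to\mathcal N$ by Theorem~\ref{t:univ}. The moments of $\mathcal N_A$ are bounded, so its fourth cumulant tends to zero. That cumulant is a positive multiple of $\sum_a\alpha_a^4\ge\|A\|^4$. This proves the necessity of $\|A\|\to0$. Sufficiency follows from \eqref{e:BE}, which we now prove.

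Applying Theorem~\ref{t:univ} to indicators smoothed on scale $N^{-1/10}$ bounds the left side of \eqref{e:BE} by $C\|A\|+CN^{-1/10+\eps}$. So we may assume $\|A\|\le N^{-1/20}$. Replacing $H$ by $-H$, we may also assume $k\le(N+1)/2$. It suffices to show that
\begin{equation}\label{e:goal}
\P\big(N\langle u_k,Au_k\rangle\le x\big)-\P\big(\langle g,Ag\rangle\le x\big)\lesssim N^{-1/2}.
\end{equation}
By Theorem~\ref{t:eth} and the Gaussian tails, we may assume $|x|\le L$.

\subsection{An Approximate Integration by Parts}
Let $K=\lceil2/\eps\rceil$. The powers of $L$ below will not depend on $K$. For $Y=(y_0,\dots,y_K)$, set $\mathsf A=NY^*AY$ and $\mathsf a=\mathsf A_{00}$. We consider two models: the Wigner model $y_j=\sigma_{j+1}u_{k+j}$, and the Gaussian model $y_j=g_{j+1}/\sqrt N$.

Let $(X_\alpha)$ now be an orthonormal basis of the Lie algebra of $\mathrm O(K+1)$ or $\mathrm U(K+1)$. Let $\partial_\alpha$ be the derivative along $Y\mapsto Ye^{sX_\alpha}$, which acts on $\mathsf A$ by conjugation. Put
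\[
\mathsf q=\sum_\alpha(\partial_\alpha\mathsf a)^2=2\sum_{j=1}^K|\mathsf A_{0j}|^2,\qquad\mathsf x_\alpha=\frac{\partial_\alpha\mathsf a}{\mathsf q},\qquad\mathcal L\Psi=-\sum_\alpha\partial_\alpha(\mathsf x_\alpha\Psi).
\]
For a function $\Psi(\mathsf A)$ that vanishes near $\{\mathsf q=0\}$,
\begin{equation}\label{e:L}
\sum_\alpha\partial_\alpha\big(h(\mathsf a)\,\mathsf x_\alpha\Psi\big)=h'(\mathsf a)\Psi-h(\mathsf a)\,\mathcal L\Psi.
\end{equation}
In the Gaussian model, \eqref{e:L} has mean zero by rotation invariance.

Let $\Psi_0=1-\chi(L\mathsf q)$ and $\Psi_j=\mathcal L^j\Psi_0$ for $j\le5$. The functions $\Psi_j$ and $\mathsf x_\alpha\Psi_j$, with their derivatives up to order $4$, are $\lesssim(1+\|\mathsf A\|)^C$. In the Gaussian model, $\mathsf q$ is $2\|Ag_1\|^2$ times an independent sum of $K$ squared moduli of standard Gaussians. Also $\P(\|Ag_1\|^2\le\frac12)\le e^{-c/\|A\|^2}$. Hence $\P(\mathsf q\le L^{-1})\le CL^{-K/2}\le CN^{-1}$. By Theorem~\ref{t:univ}, in both models
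\begin{equation}\label{e:nondeg}
\E(1-\Psi_0)\lesssim N^{-1/2}.
\end{equation}

We now pass to the Wigner model and decompose according to the size of the gaps. Let $J=\llbracket k,k+K\rrbracket$, $\Delta=\Delta_k$ and $\sep=\sep_J/\Delta$. For dyadic $y\in[N^{-1/4},1]$, set
\[
\varpi_1=\vartheta_{J,\Delta},\qquad\varpi_y=\vartheta_{J,y\Delta}-\vartheta_{J,2y\Delta}\quad(y<1).
\]
These weights are nonnegative, and at regular matrices $\varpi_y$ is supported where $y\le\sep\lesssim y$. By Theorem~\ref{t:rep},
\begin{equation}\label{e:varpi}
\E\varpi_y\lesssim y^2,\qquad\E\Big(1-\sum_y\varpi_y\Big)\lesssim N^{-1/2}.
\end{equation}
On the support of $\varpi_y$ we will smooth on the scale $\eta_y=L^{C_1}N^{-1/2}y^{-3/2}$. Here $C_1$ is a large absolute constant; until it is fixed, the powers of $L$ hidden in $\lesssim$ do not depend on it. Define the concentration function
\[
\mathfrak m=\max_y\sup_{x'\in\R}\E\big[\varpi_y\one(|\mathsf a-x'|\le\eta_y)\big].
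\]

\begin{lemma}\label{l:rough}
Let $0\le j\le4$ and $x'\in\R$. Let $h$ be smooth, with $h^{(r)}(s)\lesssim(1+|s|)^5+\eta_y^{1-r}\one(|s-x'|\le\eta_y)$ for $r\le4$. Then
\[
\E\big[\varpi_y\big(h'(\mathsf a)\Psi_j-h(\mathsf a)\Psi_{j+1}\big)\big]\lesssim N^{-1/2}+L^{-2C_1}\mathfrak m.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{l:rot} and \eqref{e:L}, the left side equals $\E\,\delta V$, where
\[
V=h(\mathsf a)V_0,\qquad V_0=\varpi_y\,\E_\sigma\Big[\Psi_j\sum_\alpha\mathsf x_\alpha\,[YX_\alpha Y^*,H]\Big].
\]
Work on the overwhelming event $\Omega\subset\mathcal R$ where \eqref{e:l1} holds for $T(v,w)=\langle v,Aw\rangle$ at all neighbors. Let $\mathcal A$ be the event that some neighbor lies in the support of $\varpi_y$. On it, all neighbors satisfy $y/2\le\sep\lesssim y$, so $\P(\mathcal A\cap\Omega)\lesssim y^2$. Put $\mathsf D=1+(Ny\Delta)^{-1}\le C/y$. As in the proof of Lemma~\ref{l:local}, at all neighbors on $\mathcal A$,
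\[
[V_0]_r\lesssim\Delta\mathsf D^r,\qquad[\mathsf a]_r\lesssim\mathsf D^r.
\]
In particular, $\mathsf a$ varies among neighbors by $\lesssim N^{-1/2}\mathsf D$, which is at most $\eta_y$ for $C_1$ large.

Let $\mathcal A'=\mathcal A\cap\{|\mathsf a-x'|\le2\eta_y\}$. On $\mathcal A\cap\Omega$, only weights $\varpi_{y'}$ with $y'\lesssim y$ are nonzero, and for these $\eta_y\lesssim\eta_{y'}$. Cover $[x'-2\eta_y,x'+2\eta_y]$ by intervals of radius $\eta_{y'}$ and use \eqref{e:varpi}. This gives
\begin{equation}\label{e:Aprime}
\P(\mathcal A'\cap\Omega)\lesssim\mathfrak m+N^{-1/2}.
\end{equation}

In the derivatives of $V$ up to order three, $h'''$ occurs only when each of three derivatives falls on a separate copy of $\mathsf a$. So the quantity inside the expectation in Proposition~\ref{p:ibp}(c) is
\begin{equation}\label{e:split}
\lesssim\Delta\mathsf D^3\one_{\mathcal A}+\Delta\mathsf D^3\eta_y^{-1}\one_{\mathcal A'}+\Delta\eta_y^{-2}\one_{\mathcal A'}\,\frac1{N^2}\sum_Q\sup\big|\nabla\mathsf a[Q]\big|^3,
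\end{equation}
where $Q$ ranges over the elementary matrices. We have $\Delta\mathsf D^3\lesssim N^{-2/3}+N^{-1}y^{-3}$. So the first term in \eqref{e:split} has mean $\lesssim N^{-2/3}$, and the second is $\lesssim N^{-1/8}\one_{\mathcal A'}$.

For the third term, first-order perturbation theory gives $\nabla\mathsf a[Q]=2\Re\langle v,Qu_k\rangle$, where
\[
v=\sum_{l\ne k}\frac{N\langle u_l,Au_k\rangle}{\lambda_k-\lambda_l}\,u_l.
\]
By \eqref{e:invsq}, $\sum_Q|\nabla\mathsf a[Q]|^2\le C\|v\|^2\lesssim(y\Delta)^{-2}$ at $H$. By \eqref{e:elem}, $\nabla\mathsf a[Q]\lesssim\mathsf D$, and it varies among neighbors by $\lesssim N^{-1/2}\mathsf D^2$. Therefore
\[
\frac\Delta{N^2}\sum_Q\sup\big|\nabla\mathsf a[Q]\big|^3\lesssim\Delta\mathsf D\big((Ny\Delta)^{-2}+N^{-1}\mathsf D^4\big)\lesssim N^{-1}y^{-3}.
\]
So the third term is $\lesssim L^{-2C_1}\one_{\mathcal A'}$. For small $\eps$ we have $N^{-1/8}\le L^{-2C_1}$, and \eqref{e:Aprime} completes the proof.
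\end{proof}

\subsection{Conclusion}
We first bound $\mathfrak m$. Apply Lemma~\ref{l:rough} with $j=0$, choosing $h$ such that $|h|\le2\eta_y$ and $h'$ is a nonnegative bump supported in $[x'-\eta_y,x'+\eta_y]$ and equal to $1$ on the middle half. By \eqref{e:nondeg} and \eqref{e:varpi},
\[
\mathfrak m\lesssim\max_y\eta_yy^2+N^{-1/2}+L^{-2C_1}\mathfrak m.
\]
We now fix $C_1$ large enough to absorb the last term. Since $\eta_yy^2\le L^{C_1}N^{-1/2}$, we get $\mathfrak m\lesssim N^{-1/2}$.

Let $h_0(s)=\one(s\le x)$ and $h_j(s)=(x-s)_+^j/j!$ for $1\le j\le5$, so that $h_{j+1}'=-h_j$. In $\E[\varpi_yh_j(\mathsf a)\Psi_j]$, mollifying $h_j$ on scale $\eta_y$ costs $\lesssim\mathfrak m$ if $j=0$, and $\lesssim\eta_yy^2$ if $j\ge1$. Both costs are $\lesssim N^{-1/2}$. The mollified $h_{j+1}$ satisfies the hypothesis of Lemma~\ref{l:rough}. Summing over the $O(\log N)$ scales $y$ and using \eqref{e:varpi}, we find
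\[
\E[h_j(\mathsf a)\Psi_j]+\E[h_{j+1}(\mathsf a)\Psi_{j+1}]\lesssim N^{-1/2},\qquad0\le j\le4.
\]
In the Gaussian model the left side vanishes, by \eqref{e:L}. Together with \eqref{e:nondeg}, this shows that in both models
\[
\P(\mathsf a\le x)+\E[h_5(\mathsf a)\Psi_5]\lesssim N^{-1/2}.
\]
The function $h_5(\mathsf a)\Psi_5$ is a $C^4$ function of the normalized observables $\mathsf A_{ij}$, with derivatives $\lesssim(1+\|\mathsf A\|)^C$. By Theorem~\ref{t:univ}, its expectations in the two models differ by $\lesssim N^{-1/2}$. This proves \eqref{e:goal}.\qed

\appendix
\section{Two Computations}\label{s:app}

\begin{proof}[Proof of \eqref{e:ipr}]
Let
\[
T_{abcd}=N^{-1/2}\big(\one_{a=b=c=d}-N^{-1}(\delta_{ab}\delta_{cd}+\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc})\big).
\]
Its Euclidean norm is bounded, and contracting any pair of slots gives $-2N^{-3/2}I$. So $\|T\|_*\le C$. Put $t(y)=T(y,y,y,y)$. Then $t(\sqrt Nu_k)=\sqrt N(N\sum_au_k(a)^4-3)$, while
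\[
t(g)=N^{-1/2}\sum_a\big(g(a)^4-6g(a)^2+3\big)-3N^{-3/2}\big(\|g\|^2-N\big)^2.
\]
The first term converges to $\sqrt{24}\,\mathcal N$, and the second tends to zero in probability. Now apply Theorem~\ref{t:univ}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:sharp}]
Normalize $A=\kappa/\|\kappa\|_{\HS}$. A product $h_{ab}h_{bc}h_{cd}$ has mean zero unless $c=a$ and $d=b$. Hence $\E\Tr(AH^3)=N^{-3/2}\|\kappa\|_{\HS}\ge cN^{-1/2}$. On the other hand, Lemma~\ref{l:input}, Theorem~\ref{t:eth} and $\sum_k\Delta_k\le C$ give
\[
\E\Tr(AH^3)=\sum_k\E\big[\lambda_k^3\langle u_k,Au_k\rangle\big]=\frac{\sqrt2}N\sum_k\gamma_k^3\,\E\widehat p_k+O(N^{-1+\eps}).
\]
Since $|\gamma_k|\le2$, some $k$ has $|\E\widehat p_k|\ge c'N^{-1/2}$. Finally, $|\widehat p_k|\prec1$ and $|\widehat p_k|\le N$. So $|\E\widehat p_k|$ is at most $2N^{\eps/2}$ times the left side of \eqref{e:BE}, plus $O(N^{-1})$.
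\end{proof}

\end{document}
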